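\documentclass{scrartcl}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\sca}[2]{\langle #1 , #2 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Wb}{\mathcal{W}_b}
\newcommand{\Yb}{\mathcal{Y}_b}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\pin}{\varphi^{\mathrm{in}}}
\newcommand{\pad}{\varphi^{\mathrm{ad}}}
\newcommand{\re}{\operatorname{Re}}

\title{On the deceleration of the mean-field polaron in the strong-coupling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

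\maketitle

\begin{abstract}
We study a moving polaron in the mean-field (Landau--Pekar) model. It has been expected to slow down by radiating phonons, but a proof has been missing. We give one at strong coupling and determine the law of motion. For an open set of initial data with small speed $c_0$, the speed after time $t$ is $2d/\log(t+e^{2d/c_0})$ up to a small relative error, where $d$ is the radius of analyticity of the Choquard ground state. The law holds until the polaron has lost any prescribed fraction of its speed, and the lost kinetic energy is found in the phonon field.
\end{abstract}

\section{Introduction}

In the mean-field description of a large polaron \cite{LP48,BNRS00}, an electron with wave function $u(x,t)\in\mathbb C$, $x\in\R^3$, is coupled to the electrostatic potential $v(x,t)\in\R$ of a polar medium through the Landau--Pekar equations
\begin{equation}\label{LP0}
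i\partial_t u=-\Delta u+vu,\qquad \eps^2\partial_t^2v=-v+\Delta^{-1}|u|^2 .
\end{equation}
Griesemer, Schmid and Schneider \cite{GSS17} showed that, as $\eps\to0$, the solutions follow the Choquard equation on bounded time intervals. That equation is Galilei invariant, so its polarons move without friction. They also pointed out that the limit $\eps\to\infty$ of strong coupling matters more in physics. In this limit \eqref{LP0} has been derived from the Fr\"ohlich model \cite{FG17,LRSS21,LMRSS21}.

For $\eps>0$ frictionless motion is doubtful. All phonons have the same frequency, so a source moving at any velocity is in resonance with some of them. Feliciangeli, Rademacher and Seiringer \cite[Section 4.1]{FRS22} therefore expected a moving polaron to be slowed down by radiation, and posed the proof of this effect as an open problem.

To state our result we measure time in units of $\eps$ and put $D=(-\Delta)^{1/2}$ and $\ph=-D(v+i\partial_tv)$. Then \eqref{LP0} becomes
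\begin{equation}\label{LP}
i\partial_tu=\eps(-\Delta-W_\ph)u,\qquad i\partial_t\ph=\ph-D^{-1}|u|^2,\qquad W_\ph:=D^{-1}\re\ph .
\end{equation}
Data in $H^1\times L^2$ have unique global solutions, bounded in this space uniformly in $t$ and $\eps$ \cite[Lemma 2.1]{FG17}. Let $e[W]$ and $\psi[W]$ be the lowest eigenvalue and the positive normalized ground state of $-\Delta-W$, and set
\[
\rho[W]:=\psi[W]^2,\qquad \sigma(\ph):=D^{-1}\rho[W_\ph].
\]
For large $\eps$ the field approximately solves $i\partial_t\ph=\ph-\sigma(\ph)$. The polaron at rest is $\ph_0=D^{-1}Q^2$, where $Q$ is the positive radial minimizer of $\norm{\nabla u}^2-\frac12\norm{D^{-1}|u|^2}^2$ under the constraint $\norm u=1$. The polaron with small velocity $c\in\R^3$ is the solution near $\ph_0$, with even real part, of
\begin{equation}\label{profile}
(1-c\cdot k)\,\ph_c=\vartheta(|c||k|)\,\sigma(\ph_c),\qquad k=-i\nabla ,
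\end{equation}
see Proposition~\ref{prop:profile}. Here $\vartheta$ is a fixed nonincreasing cutoff of Gevrey class $2$, equal to $1$ on $[0,0.6]$ and to $0$ on $[0.7,\infty)$. Without the cutoff, \eqref{profile} is the traveling wave equation that Landau and Pekar solved formally. The cutoff removes the resonant plane $c\cdot k=1$ at an exponentially small cost. We write $\psi_c=\psi[W_{\ph_c}]$ and introduce
\[
m:=\tfrac13\int Q^4,\qquad d:=-\lim_{|k|\to\infty}\frac{\log\widehat Q(k)}{|k|},\qquad V(t):=\frac{2d}{\log(t+e^{2d/c_0})} .
\]
The number $m$ is the Landau--Pekar mass in our units. The limit $d$ exists in $(0,\infty)$ by Lemma~\ref{lm:Q}, and $V(0)=c_0$.

\begin{theorem}\label{main}
For $M\ge2d$ and $0<\delta\le d/4$ there exists $K>0$ with the following property. Let $0<c_0\le1/K$ and $\eps\ge e^{K/c_0}$, and let $(u,\ph)$ be a solution of \eqref{LP} with $\norm{u(0)}=1$ and
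\[
\norm{\ph(0)-\ph_{c_0e_1}}\le e^{-\delta/c_0},\qquad \norm{u(0)-\psi[W_{\ph(0)}]}_{H^1}\le\eps^{-1}.
\]
Then there is a $C^1$ path $X$ in $\R^3$ such that, for all $t\in[0,e^{M/c_0}]$,
\begin{gather}
|\dot X(t)-V(t)e_1|\le\delta\,V(t),\label{law}\\
\min_{\alpha\in\R}\norm{u(\cdot+X(t),t)-e^{i\alpha}\psi_{\dot X(t)}}\le e^{-\delta/(5c_0)},\label{shape}\\
\Big|\,\norm{\ph(\cdot+X(t),t)-\ph_{\dot X(t)}}^2-m\big(c_0^2-|\dot X(t)|^2\big)\Big|\le\delta c_0^2 .\label{wake}
\end{gather}
\end{theorem}

\begin{remark}
The polaron thus keeps its velocity up to times of order $e^{2d/c_0}$, and afterwards slows down like $2d/\log t$. At the final time its speed is about $2d/M$ times the initial one, and $M$ is arbitrary. In particular, given any fraction less than one, for all sufficiently large $\eps$ there is an open set of normalized data that lose this fraction of their speed. The theorem makes no statement about $t\to\infty$ or about arbitrary data of low energy, see Section~\ref{sec:remarks}.
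\end{remark}

\begin{remark}\label{rem:diff}
There are two difficulties. First, the friction force is of size $e^{-2d/|c|}$. It is invisible in any expansion in $c$, and it must be bounded from below at \emph{every} small velocity. Second, phonons with $c\cdot k>1$ have negative energy in the frame of the polaron. The conservation laws therefore give no stability, and internal oscillations might grow long before the friction takes effect.
\end{remark}

We overcome the first difficulty by positivity and monotonicity in Fourier space, which hold up to the resonant plane and exclude cancellations on it (Proposition~\ref{prop:force}). For the second we remove the wake from the energy and estimate the resulting flux. Internal oscillations have frequencies bounded away from zero. They can therefore gain energy only by emitting phonons well beyond the resonant plane, and this process is exponentially slower than the friction (Proposition~\ref{prop:flux}).

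To our knowledge, no solution of \eqref{LP0} has previously been shown to decelerate. For a regularized model with a positive speed of sound, subsonic traveling waves exist \cite{Rad22}. Friction by radiation has been proved for classical particles with a rigid form factor \cite{BD02,FrG14}, whereas here the form factor is part of the unknown. The emission of dispersionless phonons by a moving polaron is discussed in the physics literature, for instance in \cite{Lak13}. Logarithmic decay caused by exponentially small radiation was predicted by Segur and Kruskal \cite{SK87} for $\phi^4$ breathers, and a solvable model of a radiating solitary wave is analyzed in \cite{Wr22}. Among our tools, symplectic modulation with a Lyapunov functional is taken from soliton dynamics \cite{FGJS04}, rearrangement in Fourier space from \cite{LS21}, and the adiabatic argument is the usual one, cf.~\cite{LRSS21}.

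We use the following notation. The $L^2$ norm is $\norm\cdot$, and $\sca fg=\re\int\overline fg$. The Fourier transform is normalized by $f=\int\widehat f(k)e^{ik\cdot x}dk$, so that $\widehat{fg}=\widehat f*\widehat g$. Functions of $k$ act as Fourier multipliers. For a function $F$ of $k=(k_1,k_\perp)$ we put $F^\circ(k_1):=\int|F(k_1,k_\perp)|\,dk_\perp$. Constants $C$ may depend on $M$ and $\delta$, but not on $c_0$, $\eps$ or $t$.

\section{Spaces, ground states and operators}

In this section we determine the decay of $\widehat Q$, study the dependence of the ground state on the potential, and introduce the operators that describe the memory of the medium. By \cite{Lieb77}, the minimizer $Q$ is unique up to translations and phases. It is smooth, decays exponentially, and solves $(-\Delta+\mu)Q=W_0Q$ with $W_0=D^{-2}Q^2$ and $\mu>0$. By \cite{Len09}, the kernel of
\[
L_+g:=(-\Delta+\mu-W_0)g-2QD^{-2}(Qg)
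\]
is spanned by $\partial_1Q,\partial_2Q,\partial_3Q$.

\begin{lemma}\label{lm:sub}
Suppose that $\widehat\psi,\widehat W\ge0$, that $(-\Delta+\mu')\psi=W\psi$ with $\mu'>0$, and that $\widehat W\ge|k|^{-2}\widehat\psi*\widehat\psi$ for $|k|\le L$. Then $f(r):=-\log\inf_{|k|\le r+3}\widehat\psi(k)$ satisfies
\[
f(r+s)\le f(r)+f(s)+C\log(2+r+s)\qquad(0\le r\le L-2,\ s\ge0),
\]
where $C$ depends only on upper bounds for $\mu'$ and $f(0)$.
\end{lemma}

\begin{proof}
Restricting the convolution to the unit ball gives $\widehat W(k)\ge(r+2)^{-2}e^{-f(0)-f(r)}$ for $|k|\le r+2$. Every $\xi$ with $|\xi|\le r+s+3$ is within distance $s+2$ of some $k_0$ with $|k_0|\le r+1$. In $(|\xi|^2+\mu')\widehat\psi(\xi)=\int\widehat W(k)\widehat\psi(\xi-k)\,dk$ we now keep only the region $|k-k_0|\le1$.
\end{proof}

\begin{lemma}\label{lm:Q}
$\widehat Q$ is positive and radially nonincreasing, and $\widehat Q(k)=e^{-(d+o(1))|k|}$ as $|k|\to\infty$, for some $d\in(0,\infty)$.
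\end{lemma}

\begin{proof}
We have
\[
\norm{D^{-1}|u|^2}^2\le(2\pi)^3\int|k|^{-2}\Big(\int|\widehat u(\xi+k)||\widehat u(\xi)|\,d\xi\Big)^2dk,
\]
with equality if $\widehat u\ge0$. By the Brascamp--Lieb--Luttinger inequality \cite{BLL74}, the right-hand side does not decrease when $|\widehat u|$ is replaced by its symmetric decreasing rearrangement. The kinetic energy does not increase. Rearranging $|\widehat Q|$ thus yields a minimizer which is radial and positive at the origin, hence equal to $Q$. The equation $(|k|^2+\mu)\widehat Q=(|k|^{-2}\widehat Q*\widehat Q)*\widehat Q$ triples the radius of the support, so $\widehat Q>0$.

By a theorem of de Bruijn and Erd\H os \cite{dBE52}, $f(n)/n$ has a limit in $[-\infty,\infty)$ whenever $f(n+n')\le f(n)+f(n')+\phi(n+n')$ with $\phi$ increasing and $\sum\phi(n)/n^2<\infty$. Lemma~\ref{lm:sub} and monotonicity therefore give the asymptotics with $d<\infty$. Finally, by the equation for $\widehat Q$, the function $a_n(b):=\int e^{b\min(|k|,n)}\widehat Q$ satisfies $a_n'\le Ca_n(e^b+a_n^2)$. So $a_n(b)$ is bounded in $n$ for small $b>0$, which shows $d>0$.
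\end{proof}

For $0\le b<d$ let $\Wb$ and $\Yb$ be the spaces of real functions with finite norms
\[
\norm W_{\Wb}:=\int e^{b|k|}|\widehat W|\,dk,\qquad \norm f_{\Yb}:=\int F\,dk+\sup F+\sup F^\circ,\quad F=(1+|k|^2)e^{b|k|}|\widehat f|,
\]
where $\widehat f$ is required to be continuous. Then $\Yb\subset H^2$ is an algebra, $Q\in\Yb$ and $W_0\in\Wb$.

\begin{lemma}\label{lm:gs}
There are $\beta>0$ and a ball $\mathcal B$ around $W_0$ in the real space $L^2+L^\infty$ such that the following holds.
\begin{itemize}
\item[(i)] For $W\in\mathcal B$, $e[W]$ is a simple isolated eigenvalue, and $e[W]$ and $\psi[W]\in H^2$ are analytic in $W$. Moreover $|\psi[W]|\le Ce^{-\beta|x|}$, $\norm{e^{\beta|x|}\psi[W]}\le C$, and
\[
|e[W]-e[W']|+\norm{\psi[W]-\psi[W']}_{H^2}+\norm{\rho[W]-\rho[W']}_{H^2\cap L^1}\le C\norm{e^{-\beta|x|}(W-W')}.
\]
\item[(ii)] For $0\le b<d$, the maps $\psi[\cdot]$ and $\rho[\cdot]$ are analytic from a neighborhood of $W_0$ in $\Wb$ to $\Yb$.
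\end{itemize}
\end{lemma}

\begin{proof}
We apply the implicit function theorem to $(\psi,e,W)\mapsto((-\Delta-W-e)\psi,\int\psi^2-1)$ at $(Q,-\mu,W_0)$. For (i) we take $\psi\in e^{-\beta(1+|x|^2)^{1/2}}H^2$ with small $\beta$, and for (ii) we take $\psi\in\Yb$. The target space is the corresponding space with two derivatives less. In both cases $-\Delta+\mu$ is an isomorphism and multiplication by $W_0$ is compact. In (i) this is because $W_0$ vanishes at infinity. In (ii) the operator is a norm limit of operators $\widehat f\mapsto g*(1_{|k|\le n}\widehat f)$ with $g\in C_c^\infty$. The derivative in $(\psi,e)$ is thus a Fredholm operator of index zero, and it is injective because $-\mu$ is simple. By continuity of the spectrum, the resulting eigenvalue is the lowest one. The Lipschitz bound follows from $e'[W]U=-\int\rho[W]U$ and $\psi'[W]U=\mathsf R(U\psi[W])$, where $\mathsf R:L^2\to H^2$ is the reduced resolvent.
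\end{proof}

By translation covariance these maps are also defined on all translates of $\mathcal B$. The energy and the momentum of the field are
\[
H(\ph):=\tfrac12\norm\ph^2+e[W_\ph],\qquad P(\ph):=\tfrac12\sca\ph{k\ph}.
\]
Since $W_\ph\in L^6$, Lemma~\ref{lm:gs} shows that $H$ and $\sigma:L^2\to H^3$ are analytic near $\ph_0$, with $\nabla H=\ph-\sigma(\ph)$.

\begin{lemma}\label{lm:hess}
The real-linear operator $\sigma'(\ph_0)$ is compact and nonnegative. The operator $L_0:=1-\sigma'(\ph_0)$ is nonnegative, and its kernel is spanned by the $\partial_j\ph_0$.
\end{lemma}

\begin{proof}
The first claim follows from $\sigma'(\ph_0)\zeta=2D^{-1}Q\mathsf RQW_\zeta$. We have $L_0\ge0$ because $\ph_0$ minimizes $H$. If $L_0\zeta=0$, then $g=\mathsf RQW_\zeta$ is orthogonal to $Q$, $\zeta=2D^{-1}(Qg)$, and $L_+g=aQ$ for some $a\in\R$. The function $Q_1=2Q+x\cdot\nabla Q$ satisfies $L_+Q_1=-2\mu Q$ and $\sca{Q_1}Q=\frac12$. Pairing with $Q_1$ gives $a=0$, so $g\in\ker L_+$. The converse follows from translation invariance.
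\end{proof}

It suffices to prove the conclusion of Theorem~\ref{main} eventually along every sequence of solutions with $c_0\to0$ and $c_0\log\eps\to\infty$. We fix such a sequence and set
\begin{equation}\label{param}
\lambda:=1/c_0,\qquad \Lambda:=\lambda^{4/5},\qquad T:=\lambda^3,\qquad \chi(k):=1-\vartheta(|k|/\Lambda).
\end{equation}
A quantity is called \emph{negligible} if it is $O(e^{-N\lambda})$ for every $N$. We write $f\lesssim g$ if $f\le e^{o(\lambda)}g$ up to a negligible term, and $\tO(g)$ for a quantity of norm $\lesssim g$. All such statements are uniform in the times and velocities considered. Powers of $\lambda$ are absorbed by this notation, and negligible terms remain negligible when integrated over times $e^{C\lambda}$. Letting $b\uparrow d$, we see for $L=O(\lambda)$ that
\begin{equation}\label{tail}
\norm f_{\Yb}\lesssim g\ \text{ for all }b<d\quad\Longrightarrow\quad\norm{1_{|k|\ge L}f}_{H^2}\lesssim g\,e^{-dL}.
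\end{equation}

We call $f$ \emph{localized} at $y$ if $\norm{e^{\beta|x-y|}f}\le C$. A multiplier $a$ is \emph{admissible} if it vanishes for $|k|\le\Lambda/2$ and $|\partial^\alpha a|\le C^{|\alpha|+1}(\alpha!)^2|k|^{-|\alpha|}$ for all $\alpha$.

\begin{lemma}\label{lm:loc}
If $a$ is admissible and $f$ is localized at $y$, then
\[
\norm{af}_{L^2(|x-y|\ge\ell)}\le C\exp(-\lambda^{1/3}\ell^{1/2})\qquad(\ell\ge\lambda).
\]
\end{lemma}

\begin{proof}
Integration by parts bounds the kernel of $a$ by $C^NN!^2\Lambda^{3-N}|x|^{-N}$ for $N\ge4$. Optimizing in $N$ gives $C\Lambda^3\exp(-(\Lambda|x|)^{1/2}/C)$ for $|x|\ge1$. Now split $f$ at $|x-y|=\ell/2$ and use that $a$ is bounded on $L^2$.
\end{proof}

In time $T$ a polaron of speed $\ge c_0/C$ covers a distance $\ge\lambda^2/C$, at which the bound of Lemma~\ref{lm:loc} is negligible. The multipliers to which we apply the lemma are products of Gevrey cutoffs with powers of $k_j$, $|k|$ and $1-c\cdot k$, of total order at most zero, and are thus admissible.

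Finally, for a path $X$ and a function $R$ of time we define the memory operator
\[
(\M_XR)(t):=\int_0^T\sin s\;e^{ik\cdot(X(t)-X(t-s))}\chi D^{-2}R(t-s)\,ds ,
\]
and write $\M_c$ if $X(t)=ct$. Directly from the definitions,
\begin{gather}
\norm{\M_XR(t)}_{\Wb}\le C\Lambda^{-4}\int_0^T\norm{R(t-s)}_{\Yb}\,ds,\label{M1}\\
\norm{(\M_X-\M_c)R(t)}_{\Wb}\lesssim\sup_{[t-T,t]}|\dot X-c|\,\sup_{[t-T,t]}\norm R_{\Yb},\qquad
\norm{(1-\chi)W_\zeta}_{\Wb}\lesssim\norm\zeta ,\label{M2}
\end{gather}
and \eqref{M1} also holds with $L^2$ and $H^2$ in place of $\Wb$ and $\Yb$. Note that $T\Lambda^{-4}\to0$.

\section{Solvability of the profile equations and the friction force}

In this section we first solve \eqref{profile}. We then restore the resonant phonons and compute the force which they exert.

\subsection{The moving polaron}

We abbreviate $\vartheta_c=\vartheta(|c||k|)$, $W_c=W_{\ph_c}$, $\rho_c=\psi_c^2$, $\mu_c=-e[W_c]$, and
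\[
r_c:=(1-c\cdot k)\ph_c-\sigma(\ph_c)=(\vartheta_c-1)D^{-1}\rho_c,\qquad L_c:=1-c\cdot k-\sigma'(\ph_c).
\]

\begin{proposition}\label{prop:profile}
For small $c$, equation \eqref{profile} has a unique solution $\ph_c$ whose real part is even and close to $\ph_0$. It has the following properties, where $p=1/|c|$ and $o(1)$ refers to $c\to0$.
\begin{itemize}
\item[(i)] The map $c\mapsto\ph_c$ is $C^2$ into $L^2$ and continuous into $H^1$, and $\partial_{c_j}\ph_c=k_j\ph_0$ at $c=0$. The vector $P(\ph_c)$ is parallel to $c$, and $\partial_{c_j}P_l(\ph_c)=\sca{k_l\ph_c}{\partial_{c_j}\ph_c}=m\delta_{jl}+o(1)$.
\item[(ii)] $\norm{W_c-W_0}_{\Wb}\le C_b|c|^2$ for $b<d$ and $|c|\le1/C_b$, and $\norm{r_c}+\norm{\partial_cr_c}\le e^{-(0.3d-o(1))p}$.
\item[(iii)] If $c=e_1/p$, then $\widehat W_c$, $\widehat\psi_c$ and $\widehat\rho_c$ are nonnegative, even in $k_1$ and nonincreasing in $|k_1|$. Moreover $\widehat\rho_c(k)\ge e^{-(d+o(1))p}$ for $|k|\le p+1$.
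\end{itemize}
\end{proposition}

\begin{proof}
(i) Equation \eqref{profile} is equivalent to the equation $\phi=a_c\sigma(\phi)$ for $\phi=\re\ph_c$, with $a_c=\vartheta_c/(1-(c\cdot k)^2)$. We have $|a_c-1|\le C|c|^2|k|^2$ and $|\partial_c^na_c|\le C|k|^n$ for $n\le3$, and the latter bound also holds for $\vartheta_c/(1-c\cdot k)$. By Lemma~\ref{lm:hess}, $\sigma'(\ph_0)$ has norm less than one on real even functions. Hence $\phi\mapsto a_c\sigma(\phi)$ is a contraction near $\ph_0$ on this subspace, and it is $C^2$ in $c$. Its iterates $\phi_n$ starting from $\ph_0$ satisfy $\norm{\phi_n-\ph_0}\le C|c|^2$. The remaining claims follow from $\ph_c=\vartheta_c(1-c\cdot k)^{-1}\sigma(\phi)$, rotation covariance and $\norm{\nabla\ph_0}^2=3m$.

(ii) The potentials $U_n=D^{-1}\phi_n$ satisfy $U_{n+1}=a_cD^{-2}\rho[U_n]$. Treating $|k|\le L$ and $|k|>L$ separately and using Lemma~\ref{lm:gs}(ii), we get
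\[
\norm{U_{n+1}-W_0}_{\Wb}\le C_{b,L}|c|^2+C_bL^{-4}\norm{U_n-W_0}_{\Wb}
\]
as long as $U_n$ is close to $W_0$ in $\Wb$. With $L$ large, induction and Fatou's lemma give the first claim. It implies $\norm{r_c}\le e^{-(0.6d-o(1))p}$. Since $\partial_c^2r_c$ is bounded, Taylor's formula gives the bound on $\partial_cr_c$ with half of this exponent.

(iii) Let $\mathcal C$ be the cone of nonnegative functions of $k$ that are invariant under rotations about $e_1$, even in $k_1$ and nonincreasing in $|k_1|$. It is preserved by products, convolutions and limits, and it contains $\widehat W_0$. It also contains $a_c|k|^{-2}$, since $|k|^2(1-|c|^2k_1^2)$ increases with $|k_1|$ as long as $|c|^2|k|^2\le\frac12$. If $\widehat U_n\in\mathcal C$, then $e^{t(\Delta+U_n)}$ preserves the functions with Fourier transform in $\mathcal C$, by the Trotter formula. Applying it to a Gaussian and letting $t\to\infty$ shows that $\psi[U_n]$ is such a function, and so $\widehat U_{n+1}\in\mathcal C$. The first claim follows in the limit $n\to\infty$.

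Let $f_c$ be the function of Lemma~\ref{lm:sub} for $\psi_c$, where $L=0.6p$. By (ii), $f_c\to f_0$ locally uniformly. Fix a large $n$ and write $p/2=2^jr$ with $r\in[n,2n]$. Applying the lemma $j$ times with equal arguments gives
\[
\frac{f_c(p/2)}{p/2}\le\frac{f_c(r)}r+\frac{C\log n}n .
\]
Hence $f_c(p/2)\le(d+o(1))p/2$. Finally, $\widehat\rho_c(k)=\widehat\psi_c*\widehat\psi_c(k)\ge e^{-2f_c(p/2)}$ for $|k|\le p+1$.
\end{proof}

Differentiation with respect to $c$ yields
\begin{equation}\label{ident}
L_c\partial_{c_j}\ph_c=k_j\ph_c+\partial_{c_j}r_c,\qquad
\partial_{c_j}H(\ph_c)=c\cdot\partial_{c_j}P(\ph_c)+\sca{r_c}{\partial_{c_j}\ph_c}.
\end{equation}
In particular $H(\ph_c)=H(\ph_0)+\frac m2|c|^2+o(|c|^2)$.

From now on all velocities satisfy $dc_0/M\le|c|\le1.1c_0$. We fix $\omega\in(0,\delta/(100M)]$ so small that $L_0\ge2\omega$ on the orthogonal complement of its kernel.

\begin{lemma}\label{lm:coer}
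If $\widehat\zeta$ is supported in $|c||k|\le1-2\omega$, then
\[
\sca\zeta{L_c\zeta}\ge\omega\norm\zeta^2-C|\sca{i\zeta}{\partial_c\ph_c}|^2 .
\]
\end{lemma}

\begin{proof}
Split $\zeta=\zeta_1+\zeta_2$ at the frequency $|k|=\lambda^{1/2}$. Since $\sigma'(\ph_c)\to\sigma'(\ph_0)$ in norm and the limit is compact,
\[
\sca\zeta{L_c\zeta}\ge\sca{\zeta_1}{L_0\zeta_1}+2\omega\norm{\zeta_2}^2-o(1)\norm\zeta^2 .
\]
Now use Lemma~\ref{lm:hess} and $\sca{\zeta_1}{\nabla\ph_0}=-\sca{i\zeta}{\partial_c\ph_c}+o(1)\norm\zeta$.
\end{proof}

\subsection{The steady wake}

A density moving with velocity $c$ generates a retarded potential. We regularize it by a negligible damping $\gamma:=\exp(-\lambda^{1.1})$ and put
\[
G_\gamma(k):=\frac1{|k|^2}\int_0^\infty e^{-\gamma s+isc\cdot k}\sin s\,ds=\frac1{|k|^2\,(1-(c\cdot k+i\gamma)^2)} .
\]
In coordinates in which $c=e_1/p$,
\begin{equation}\label{nu}
\nu:=\int\sup_{k_\perp}\chi|G_\gamma|\,dk_1\le C\Lambda^{-1}+Cp^{-1}\log(1/\gamma)\le C\lambda^{0.1},\qquad\text{so}\quad\nu\Lambda^{-2}\to0 .
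\end{equation}

\begin{lemma}\label{lm:steady}
The equations
\begin{equation}\label{steady}
W=(1-\chi)W_c+\chi G_\gamma S_c,\qquad S_c=\rho[W]
\end{equation}
have a unique solution with $W$ near $W_0$ in $\mathcal W_0$. For $0\le b<d$ and $p=1/|c|$,
\begin{equation}\label{steady1}
\norm{W-W_c}_{\Wb}+\norm{S_c-\rho_c}_{\Yb}\lesssim e^{-0.6(d-b)p}.
\end{equation}
Moreover $S_c-\rho[(1-\chi)W_c+\M_cS_c]$ is negligible in $\Yb$, and $\norm{S_c-S_{c'}}_{\Yb}\lesssim|c-c'|$.
\end{lemma}

\begin{proof}
The multiplier $\chi G_\gamma:\Yb\to\Wb$ has norm at most $C\nu\Lambda^{-2}$, and $(1-\chi)W_c\to W_0$ in $\Wb$. So \eqref{steady} is solved by contraction in each $\Wb$, and these solutions coincide. Since $W_c=\vartheta_cG_0\rho_c$,
\begin{equation}\label{heq}
W-W_c=G_\gamma\big(\chi(S_c-\rho_c)+(1-\vartheta_c)\rho_c\big)+\chi\vartheta_c(G_\gamma-G_0)\rho_c .
\end{equation}
The last term is negligible. The term with $1-\vartheta_c$ is $\lesssim e^{-0.6(d-b)p}$ in $\Wb$, because $\rho_c$ is bounded in $\mathcal Y_{b'}$ for all $b'<d$. The first term can be absorbed, and \eqref{steady1} follows.

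By Lemma~\ref{lm:loc}, $e^{-\beta|x|}(\chi G_\gamma-\M_c)S_c$ is negligible in $L^2$. By Lemma~\ref{lm:gs}(i), the difference of the two densities in the statement is negligible in $L^1$, so its Fourier transform is uniformly negligible. As it is bounded in $\mathcal Y_{b'}$ for $b<b'<d$, it is negligible in $\Yb$. The last claim follows from this equation for $S_c$ together with \eqref{M1} and \eqref{M2}.
\end{proof}

By uniqueness $S_c$ is invariant under rotations about $c$. Let $w$ be an admissible radial multiplier with $w=1$ for $|k|\ge1/|c|$. In the following integral, Lemma~\ref{lm:loc} allows us to replace $T$ by $\infty$. Fourier inversion then gives, up to a negligible error,
\begin{equation}\label{force}
\int_0^T\sca{e^{-is(1-c\cdot k)}D^{-1}S_c}{wkD^{-1}S_c}\,ds=\Gamma(c)\frac c{|c|},\qquad
\Gamma(c):=\frac{8\pi^4}{|c|^2}\int_{c\cdot k=1}\frac{|\widehat S_c|^2}{|k|^2},
\end{equation}
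where the last integral is with respect to surface measure. We will see that $\Gamma$ is the friction force.

\begin{proposition}\label{prop:force}
$\Gamma(c)=e^{-(2d+o(1))/|c|}$.
\end{proposition}

\begin{proof}
The upper bound follows from $|\widehat S_c|\le C_be^{-b|k|}$ for all $b<d$. For the lower bound let $c=e_1/p$ and put $p'=p-\sqrt\gamma$, $b=d/2$ and $\e=e^{-1.05dp}$. With $W$ from \eqref{steady}, set
\[
h=\widehat W-\widehat W_c,\qquad \tilde g=\widehat{\psi[W]}-\widehat\psi_c,\qquad g=1_{|k|>\Lambda}\,\tilde g,\qquad r=\widehat S_c-\widehat\rho_c .
\]
We use the weight $\varpi(k_1)=\min\{1,e^{b(k_1-p)}\}$ and the norms
\[
|f|_\infty=\sup\varpi f^\circ,\qquad |f|_1=\int\varpi f^\circ\,dk_1 .
\]
Since $\varpi(x+y)\le e^{b|y|}\varpi(x)$, convolution with $\widehat W_c$ or $\widehat\psi_c$ is uniformly bounded for $|\cdot|_\infty$, and $|\widehat\psi_c*f|_\infty\le C|f|_1$.

\emph{Step 1: linearization.} Subtracting the eigenvalue equations, we find
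\[
(|k|^2+\mu_c)\tilde g=\widehat W_c*\tilde g+\widehat\psi_c*h+h*\tilde g+(e[W]+\mu_c)\widehat{\psi[W]},\qquad r=2\widehat\psi_c*\tilde g+\tilde g*\tilde g .
\]
By \eqref{steady1}, used with $b=d/2$ and with $b=0$, each of the terms $h*\tilde g$, $\tilde g*\tilde g$, $(e[W]+\mu_c)\widehat{\psi[W]}$ and $\tilde g-g$ satisfies $\sup(e^{b|k|}f)^\circ\lesssim e^{-0.6dp}$. As $\varpi\le e^{b|k|-bp}$, these terms are $O(\e)$ in $|\cdot|_\infty$. With $a=1_{|k|>\Lambda}(|k|^2+\mu_c)^{-1}$ and \eqref{heq} we obtain
\begin{gather}
g=a\,(\widehat W_c*g+\widehat\psi_c*h)+O(\e),\qquad r=2\widehat\psi_c*g+O(\e)\qquad\text{in }|\cdot|_\infty,\label{lin1}\\
h=G_\gamma\big(\chi r+(1-\vartheta_c)\widehat\rho_c\big)+O(\e)\qquad\text{in }|\cdot|_1 .\label{lin2}
\end{gather}

\emph{Step 2: almost positivity.} Let $f_+=\max\{\re f,0\}$, and let $Nf=|f-f_+|$ be the pointwise distance of $f$ from $[0,\infty)$. Then $N$ is subadditive, and $N(f'*f)\le f'*Nf$ for $f'\ge0$. Put
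\[
\Sigma:=\sup_{k_1\ge p'}(r^\circ+\widehat\rho_c^{\,\circ}),
\]
and let $E$ denote any quantity bounded by $o(1)\Sigma+C\e$. We estimate $Nh$ from \eqref{lin2} in three regions. For $|k_1|\le p'$, $G_\gamma$ is positive up to a negligible relative error. For $k_1\ge p'$ we take absolute values. For $k_1\le-p'$ we have $\varpi\lesssim e^{-dp}$ and $r^\circ+\widehat\rho_c^{\,\circ}\lesssim e^{-dp}$. Together with \eqref{lin1} this gives
\begin{gather*}
|Nh|_1\le\nu|Nr|_\infty+\nu\Sigma+C\e,\qquad |Nr|_\infty\le C|Ng|_\infty+C\e,\\
|Ng|_\infty\le C\Lambda^{-2}(|Ng|_\infty+|Nh|_1)+C\e .
\end{gather*}
By \eqref{nu}, $|Ng|_\infty+|Nr|_\infty+\Lambda^{-2}|Nh|_1\le E$. Hence, in $|\cdot|_\infty$,
\begin{equation}\label{pos}
g_+=a\,(\widehat W_c*g_++\widehat\psi_c*h_+)+E,\qquad r=2\widehat\psi_c*g_++E .
\end{equation}
It remains to show that $\Sigma$ is controlled by the values at $k_1=p'$.

\emph{Step 3: almost monotonicity.} For $f\ge0$ on $\R$ let $[f]=\sup_{y\ge p'}\int_y^{y+1}f$. Suppose that $U\ge0$ is even and nonincreasing on $[0,\infty)$, and that $U(0)$, $\int U$ and $1/U(1)$ are at most $C$. Then
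\begin{equation}\label{mono}
U*f(y)\le C\,U*f(y_0)+C[f]\qquad(y\ge p',\ p'-1\le y_0\le p').
\end{equation}
Indeed, $U(y-x)\le CU(y_0-x)$ for $x\le p'$, and the region $x>p'$ contributes at most $C[f]$. By Proposition~\ref{prop:profile}(ii) and (iii), \eqref{mono} applies to $\widehat\psi_c^{\,\circ}$, and also to the convolutions of $\widehat\psi_c^{\,\circ}$ and $\widehat W_c^\circ$ with $1_{[-1/2,1/2]}$.

Let $\Phi=\widehat W_c^\circ*g_+^\circ+\widehat\psi_c^{\,\circ}*h_+^\circ$. By \eqref{pos},
\[
g_+^\circ\le Cp^{-2}\Phi+E\quad\text{on }[p',\infty),\qquad p^{-2}\Phi\le Cg_+^\circ+E\quad\text{on }[p'-1,p'].
\]
For the second bound we used that $a\ge p^{-2}/C$ for $|k_\perp|\le4p$, and that $|k_\perp|>4p$ contributes only $O(e^{-4bp})$ to $\Phi$. Now \eqref{mono} with $y_0=p'-\frac12$ yields
\[
[g_+^\circ]\le Cp^{-2}\Big(\int_{p'-1}^{p'}\Phi+[g_+^\circ]+[h_+^\circ]\Big)+E .
\]
By \eqref{lin2}, $[h_+^\circ]\le\nu\Sigma+C\e$. It follows that
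\[
[g_+^\circ]\le C\int_{p'-1}^{p'}g_+^\circ+E\le C\,\widehat\psi_c^{\,\circ}*g_+^\circ(p')+E .
\]
Put $B=\widehat\rho_c^{\,\circ}(p')+2\widehat\psi_c^{\,\circ}*g_+^\circ(p')$. From \eqref{pos}, \eqref{mono} with $y_0=p'$, and the monotonicity of $\widehat\rho_c^{\,\circ}$ we get $\Sigma\le CB+E$, and thus $\Sigma\le CB+C\e$.

\emph{Step 4: conclusion.} By Proposition~\ref{prop:profile}(iii), $B\ge e^{-(d+o(1))p}$, which is much larger than $\e$. So $E=o(B)$, and \eqref{pos} gives
\[
\re\int\widehat S_c(p',k_\perp)\,dk_\perp\ge B-E\ge e^{-(d+o(1))p}.
\]
The function $\widehat S_c$ is uniformly Lipschitz, because $S_c$ is localized, and it is bounded by $Ce^{-b|k|}$. We may therefore replace $p'$ by $p$ and restrict the integral to $|k_\perp|\le4p$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Error estimates and deceleration result}

In this section we compare the solution with a moving polaron of slowly varying velocity. The error has to remain small over the whole time on which the force $\Gamma$ acts. We set
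\[
\eta:=e^{-\delta\lambda/4},\qquad \tau:=\eta^{-3},\qquad \theta:=1-4\omega,\qquad A(t):=e^{-d/V(t)}=(t+e^{2d\lambda})^{-1/2}.
\]
By our choice of $\delta$ and $\omega$ we have, for $0\le t\le2e^{M\lambda}$,
\begin{equation}\label{sizes}
A^\theta\le\eta^4,\qquad A^{-9\omega}\le\eta^{-1/4},\qquad\int_0^tA^{2\theta}\lesssim\eta^{-1/4},\qquad\norm{r_c}+\norm{\partial_cr_c}\le\eta^4 .
\end{equation}
Moreover, $1/V$ varies by $O(\eta^5)$ on intervals of length $2\tau$.

\subsection{Decomposition of the field}

Let $c_*=c_0e_1$ and $\pin=\ph(0)-\ph_{c_*}$, so that $\norm\pin\le\eta^4$. Write $\rho(t)=\rho[W_{\ph(t)}]$ and $\sigma(t)=D^{-1}\rho(t)$. Let $\Pi_t=\vartheta_1(V(t)|k|)$, where $0\le\vartheta_1\le1$ is a Gevrey cutoff of class $2$ that equals $1$ on $[0,\theta]$ and $0$ on $[1-3\omega,\infty)$. By Duhamel's formula, $\ph=\ph^\flat+\ph^\sharp+\pad$ with
\begin{align*}
\ph^\flat(t)&:=e^{-it}(\ph_{c_*}+\Pi_t\pin)+i\int_0^te^{-i(t-s)}\Pi_s\sigma(s)\,ds,\\
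\ph^\sharp(t)&:=e^{-it}(1-\Pi_t)\pin+i\int_0^te^{-i(t-s)}(1-\Pi_s)\sigma(s)\,ds,\\
\pad(t)&:=i\int_0^te^{-i(t-s)}D^{-1}(|u(s)|^2-\rho(s))\,ds .
\end{align*}
Here $\ph^\flat$ will carry the polaron and $\ph^\sharp$ the wake. We have
\begin{equation}\label{flat}
\partial_t\ph^\flat=-i\ph^\flat+i\Pi_t\sigma+f,\qquad f=e^{-it}\dot\Pi_t\pin,\qquad\sup\norm f+\int_0^{e^{M\lambda}}\norm f\,dt\le C\eta^4 .
\end{equation}
The velocity $c(t)$, the position $X(t)$ and the error $\zeta(t)$ are defined by
\begin{equation}\label{mod}
P(\ph_c)=P(\ph^\flat),\qquad \Phi:=\ph^\flat(\cdot+X)=\ph_c+\zeta,\qquad\sca{i\zeta}{\partial_c\ph_c}=0 .
\end{equation}
By Proposition~\ref{prop:profile}(i) and the implicit function theorem, they exist and are $C^1$ as long as $\norm\zeta\le\eta$ and $|c|$ stays in the range fixed above. Initially, $c(0)-c_*$, $X(0)$ and $\zeta(0)$ are $O(\eta^4)$. For $t<0$ we put $c(t)=c_*$ and $X(t)=X(0)+c_*t$.

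Until the end of Section~\ref{sec:est} we work on an interval $[0,t_*]\subset[0,e^{M\lambda}]$ on which
\begin{equation}\label{boot}
\norm\zeta\le\eta,\qquad|\dot X-c|\le\eta,\qquad|c-Ve_1|\le\frac\omega{32}V,\qquad W_\ph(\cdot+X)\in\mathcal B .
\end{equation}
In particular $\dot X_1\ge c_0/C$, and $\widehat\zeta(t)$ is supported in $|k|\le(1-3\omega)/V(t)$. Hence Lemma~\ref{lm:coer} applies to $\zeta(t)$ and $c(t')$ whenever $|t-t'|\le\tau$.

\begin{lemma}\label{lm:ad}
The quantities $\min_\alpha\norm{u-e^{i\alpha}\psi[W_\ph]}$, $\norm\pad$ and $H(\ph(t))-H(\ph(0))$ are negligible.
\end{lemma}

\begin{proof}
The derivatives $\partial_tW_\ph=D^{-1}\operatorname{Im}\ph$ and $\partial_t^2W_\ph=D^{-2}|u|^2-W_\ph$ are bounded in $L^6$. With $\psi=\psi[W_\ph]$ and $e=e[W_\ph]$, the function $g=\mathsf R\dot\psi$ and its time derivative are therefore bounded in $H^2$. For $\tilde u=e^{i\eps\int_0^te}u$ we have
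\[
\frac d{dt}\int\psi\tilde u=\int\dot\psi\,\tilde u=\int g\,(-\Delta-W_\ph-e)\tilde u=\frac i\eps\int g\,\partial_t\tilde u .
\]
Integrating by parts in time gives $|\int\psi u|\ge1-C(1+t)/\eps$. Since $c_0\log\eps\to\infty$, this proves the first claim. Consequently $|u|^2-\rho$ is negligible in $L^{6/5}$, and $F=D^{-1}(|u|^2-\rho)$ is negligible in $L^2$. The other two claims follow, because $\frac d{dt}H(\ph)=\sca{\ph-\sigma}{iF}$.
\end{proof}

\subsection{Integral equations and estimates for the error}\label{sec:est}

The perturbation $\pin$ is merely in $L^2$, and it may be much larger than the resonant radiation. However, the polaron passes each part of it only once. We use this to split the co-moving density $R(t):=\rho(\cdot+X(t),t)$ into an analytic part and a remainder that is square integrable in time.

\begin{lemma}\label{lm:split}
There is a function $R^a$, localized at $0$ and bounded in every $\Yb$, such that $R^a=S_{c_*}$ for $t<0$ and
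\begin{equation}\label{delay}
R^a(t)=\rho\big[(1-\chi)W_{\Phi(t)}+\M_XR^a(t)\big]\qquad(0\le t\le t_*).
\end{equation}
Put $R^r=R-R^a$, and let $\varrho_0(t)$ be the $L^2$ norm of $\pin$ on the slab $|x_1-X_1(t)|\le\lambda^2$. Then
\[
\varrho(t):=\varrho_0(t)+\norm{R^r(t)}_{H^2}+\int_{\max(t-T,0)}^t\norm{R^r(s)}_{H^2}\,ds+\eta^41_{[0,T]}(t)
\]
satisfies $\norm\varrho_{L^\infty(0,t_*)}+\norm\varrho_{L^2(0,t_*)}\lesssim\eta^4$.
\end{lemma}

\begin{proof}
By \eqref{M2} and Proposition~\ref{prop:profile}(ii), $(1-\chi)W_\Phi\to W_0$ in $\Wb$, uniformly in $t$. So \eqref{M1} and Lemma~\ref{lm:gs}(ii) allow us to solve \eqref{delay} by contraction in $C([0,t_*],\Yb)$. By uniqueness the solution does not depend on $b$.

For $s<0$ define $\rho(s)=\vartheta_{c_*}\rho_{c_*}(\cdot-c_*s)$, $\sigma(s)=D^{-1}\rho(s)$, and $R(s)$ as above. Then $\norm{R^r(s)}_{H^2}\lesssim\eta^4$ for $s<0$, by \eqref{steady1}. Equation \eqref{profile} gives $\ph_{c_*}=e^{-iT}\ph_{c_*}(\cdot+c_*T)+i\int_{-T}^0e^{is}\sigma(s)\,ds$, and hence
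\[
\chi\ph(t)=e^{-it}\chi\pin+e^{-i(t+T)}\chi\ph_{c_*}(\cdot+c_*T)+i\int_{-T}^te^{-i(t-s)}\chi\sigma(s)\,ds+\chi\pad .
\]
We apply $D^{-1}\re$ to this identity. By Lemma~\ref{lm:loc}, the following contributions are negligible near $X(t)$: the second term, the part $s\le t-T$ of the integral, and the part of $\pin$ outside the slab. Since $(1-\chi)\ph^\sharp=0$, we obtain
\[
W_\ph(\cdot+X)=(1-\chi)W_\Phi+\M_XR+W_{\mathrm{err}},\qquad\norm{e^{-\beta|x|}W_{\mathrm{err}}}\lesssim\varrho_0 .
\]
Comparing with \eqref{delay} by means of Lemma~\ref{lm:gs}(i) and \eqref{M1}, we get
\[
\norm{R^r(t)}_{H^2}\le\tO(\varrho_0(t))+C\Lambda^{-4}\int_0^T\norm{R^r(t-s)}_{H^2}\,ds .
\]
Each point of space lies in the slab for a time at most $C\lambda^3$, so $\varrho_0$ is $\lesssim\eta^4$ in both $L^\infty$ and $L^2$. As $T\Lambda^{-4}\to0$, Young's inequality gives the assertion.
\end{proof}

Next we compute how much energy and momentum leave $\ph^\flat$. Since $\Pi_t\ph_{c_*}=\ph_{c_*}$,
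\begin{equation}\label{Psi}
\Psi:=\ph-\Pi_t\ph^\flat=e^{-it}(1-\Pi_t^2)\pin+i\int_0^te^{-i(t-s)}(1-\Pi_t\Pi_s)\sigma(s)\,ds+\pad .
\end{equation}
We have $\frac d{dt}e[W_\ph]=-\sca\sigma{\dot\ph}=-\sca\ph{i\sigma}$. Translation invariance of $e$ gives $\sca\ph{ik\sigma}=\int W_\ph\nabla\rho=0$. With \eqref{flat} and $P=P(\ph^\flat)$, it follows that
\begin{equation}\label{balance}
\frac d{dt}\Big(\tfrac12\norm{\ph^\flat}^2+e[W_\ph]\Big)=-\sca\Psi{i\sigma}+O(\norm f),\qquad\dot P=-\sca\Psi{ik\sigma}+O(\lambda\norm f).
\end{equation}

Let $q\in\{1,k_1,k_2,k_3\}$. By Lemma~\ref{lm:loc}, only the times $s\ge t-T$ and the part of $\pin$ in the slab contribute to $\sca\Psi{iq\sigma(t)}$, up to negligible errors. For these $s$ the multipliers in \eqref{Psi} vanish when $|k|<\theta/V(t)-1$. By \eqref{tail},
\begin{equation}\label{high}
\norm{1_{|k|\ge\theta/V(t)-1}\,\rho(s)}\lesssim A(t)^\theta+\norm{R^r(s)} .
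\end{equation}
Therefore
\begin{equation}\label{crude}
|\sca\Psi{iq\sigma}|\lesssim(A^\theta+\varrho)^2 .
\end{equation}
More precisely, let $I=[t_1,t_2]\subset[0,t_*]$ have length at most $\tau$, and put
\[
w:=1-\Pi_{t_1}^2,\qquad\s:=D^{-1}R^a,\qquad\Psi^a(t):=i\int_0^Te^{-is}e^{ik\cdot(X(t)-X(t-s))}\s(t-s)\,ds .
\]
We replace $R$ by $R^a$ and the multipliers $1-\Pi_t\Pi_s$ by $w$, from which they differ by $O(\eta^4)$. This gives
\begin{equation}\label{fine}
\sca\Psi{iq\sigma}=\sca{w\Psi^a}{iq\s}+\tO\big(\eta^3A^{2\theta}+\varrho(A^\theta+\varrho)\big)\qquad(t\in I).
\end{equation}
For $t\le T$ this holds trivially by \eqref{crude}, since then $\varrho\ge A^\theta$. By \eqref{sizes} and the Cauchy--Schwarz inequality,
\begin{equation}\label{rough}
\int_0^{t_*}\varrho(A^\theta+\varrho)\,dt\lesssim\eta^{7/2}.
\end{equation}

\begin{lemma}\label{lm:mod}
We have $|\dot c|\lesssim\eta^4$, and $|c(t)-c(t')|\lesssim\eta^4$ for $|t-t'|\le2\tau$. Moreover,
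\begin{gather}
|e[W_\ph]-e[W_\Phi]|+\norm{\psi[W_\ph](\cdot+X)-\psi[W_\Phi]}+\norm{\sigma(\cdot+X)-\sigma(\Phi)}\lesssim\eta^4,\label{local}\\
|\dot X-c|\le C\lambda\norm\zeta^2+\eta^3,\qquad\norm{i\dot\zeta-L_c\zeta}\lesssim\eta^2,\label{modeq}\\
\norm{R^a(t)-S_{c(t)}}_{\Yb}\lesssim\eta\qquad(0\le b<d).\label{close}
\end{gather}
\end{lemma}

\begin{proof}
Since $|\dot c|\le C|\dot P|$, the first two claims follow from \eqref{flat}, \eqref{balance} and \eqref{crude}. The argument that gave \eqref{crude} also shows $\norm{e^{-\beta|x-X|}W_{\ph^\sharp}}\lesssim A^\theta+\varrho\lesssim\eta^4$. So \eqref{local} follows from Lemmas~\ref{lm:gs}(i) and~\ref{lm:ad}.

By \eqref{flat}, \eqref{high} and \eqref{local}, $i\dot\Phi=(1-\dot X\cdot k)\Phi-\sigma(\Phi)+\tO(\eta^4)$. Expanding around $\ph_c$ gives
\[
i\dot\zeta=L_c\zeta-(\dot X-c)\cdot k\Phi+O(\norm\zeta^2)+\tO(\eta^4).
\]
We pair this with $\partial_{c_j}\ph_c$. By the orthogonality in \eqref{mod}, the left-hand side gives $O(\eta|\dot c|)$. By \eqref{ident} and $P(\Phi)=P(\ph_c)$,
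\[
\sca{L_c\zeta}{\partial_{c_j}\ph_c}=\sca\zeta{k_j\ph_c}+O(\eta^5)=-P_j(\zeta)+O(\eta^5),\qquad|P(\zeta)|\le C\lambda\norm\zeta^2 .
\]
Since $\sca{k_l\Phi}{\partial_{c_j}\ph_c}=m\delta_{jl}+o(1)$, both bounds in \eqref{modeq} follow.

Finally, subtract the finite-memory equation for $S_{c(t)}$ in Lemma~\ref{lm:steady} from \eqref{delay}. By \eqref{M1}, \eqref{M2} and the bounds just proved, the supremum $Y$ of the left-hand side of \eqref{close} satisfies $Y\le\tO(\eta)+C_bT\Lambda^{-4}Y$. This proves \eqref{close}.
\end{proof}

We can now derive the equation of motion and integrate it.

\begin{proposition}\label{prop:motion}
We have
\[
\dot P=-\Gamma(c)\Big(\frac c{|c|}+O(\eta^{1/2})\Big)+E(t),\qquad\int_0^{t_*}|E|\,dt\le\eta^3 .
\]
Consequently $\int_0^{t_*}|\dot P|\,dt\le Cc_0$, and $|c-Ve_1|=o(1)V$ uniformly on $[0,t_*]$.
\end{proposition}

\begin{proof}
We use \eqref{fine} with $t_1=t$ and $q=k$. There we replace $\s$ by $D^{-1}S_{c(t)}$ and $X(t)-X(t-s)$ by $c(t)s$. By Lemma~\ref{lm:mod} and \eqref{tail}, the error is $\tO(\eta A^{2\theta})$. Since $w=1$ for $|k|\ge1/|c|$, the main term is \eqref{force}. By Proposition~\ref{prop:force} and \eqref{boot} we have $A^{2+\omega}\lesssim\Gamma(c)$, so \eqref{sizes} gives $\eta A^{2\theta}\lesssim\eta^{3/4}\Gamma(c)$. The first claim now follows from \eqref{flat}, \eqref{balance} and \eqref{rough}.

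Recall that $P$ points in the direction of $c$. Integrating the equation for $|P|$ gives $\int\Gamma\le Cc_0$, and hence the bound on $\int|\dot P|$. The direction of $c$ changes by at most $C\lambda\int(\eta^{1/2}\Gamma+|E|)=o(1)$. The speed satisfies
\[
\frac d{dt}|c|=-e^{-2d/|c|+o(\lambda)}+E_1,\qquad\int_0^{t_*}|E_1|\le C\eta^3 .
\]
For $y=|c|-\int_0^tE_1$ this means $\frac d{dt}e^{2d/y}=e^{o(\lambda)}$. Therefore $2d/y=\log(t+e^{2d\lambda})+o(\lambda)$, which is the last claim.
\end{proof}

It remains to address the second difficulty of Remark~\ref{rem:diff}. The rate at which $\ph^\flat$ loses energy in the co-moving frame is
\[
J(t):=\sca\Psi{i(1-\dot X\cdot k)\sigma}.
\]
The bound \eqref{crude} is far too weak for $J$. We need a one-sided bound whose integral is $o(\eta^2)$.

\begin{proposition}\label{prop:flux}
For every interval $I=[t_1,t_2]\subset[0,t_*]$ of length at most $\tau$, with $A_1=A(t_1)$,
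\[
-\int_IJ\,dt\lesssim\tau\big(\eta^3A_1^{2\theta}+\eta^2A_1^{2+\omega/8}\big)+\int_I\varrho(A^\theta+\varrho)\,dt .
\]
\end{proposition}

\begin{proof}
Throughout the proof $c=c(t_1)$ is fixed. We put $\Omega=1-c\cdot k$, $\s_0=D^{-1}S_c$, $\s_1=\s-\s_0$ and $R_I=1_I(t)(R^a-S_c)$. On $[t_1-T,t_2]$ we have $|\dot X-c|\lesssim\eta^2$ and $\norm{R^a-S_c}_{\Yb}\lesssim\eta$, by Lemmas~\ref{lm:steady} and~\ref{lm:mod}. By \eqref{tail}, on the support of $w$ the $H^1$ norms of $\s_0$ and $\s_1$ are $\lesssim A_1^\theta$ and $\lesssim\eta A_1^\theta$, respectively. By \eqref{fine} we may replace $J$ by $\sca{w\Psi^a}{i(1-\dot X\cdot k)(\s_0+\s_1)}$.

\emph{Step 1: reduction to a quadratic form.} We have
\[
\partial_t\Psi^a=-i(1-\dot X\cdot k)\Psi^a+i\s(t)-ie^{-iT}e^{ik\cdot(X(t)-X(t-T))}\s(t-T).
\]
We pair this with $w\s_0$. The last term is negligible by Lemma~\ref{lm:loc}. The middle term gives zero, because $\s$ and $w\s_0$ are real. The contribution of $\s_0$ to $J$ is thus $\frac d{dt}\sca{\Psi^a}{w\s_0}$, and its integral over $I$ is $\lesssim A_1^{2\theta}=\tau\eta^3A_1^{2\theta}$.

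In the contribution of $\s_1$ we replace $\dot X$ by $c$ and $X(t)-X(t-s)$ by $cs$, at the cost of $\tO(\eta^3A_1^{2\theta})$. The result is
\[
\int_0^T\sca{e^{-is\Omega}(\s_0+\s_1(t-s))}{w\Omega\s_1(t)}\,ds .
\]
Here $\s_0$ contributes $\sca{i(e^{-iT\Omega}-1)\s_0}{w\s_1}$, which is negligible for the same two reasons as before. We integrate the remaining term over $I$. Replacing $\s_1$ by $1_I\s_1$ costs $\tO(\eta^2A_1^{2\theta})$, and replacing $T$ by $\infty$ is negligible. By symmetry in the two times we arrive at
\begin{equation}\label{quad}
\tfrac12\sca Z{w\Omega D^{-2}Z},\qquad Z:=\int_\R e^{it\Omega}R_I(t)\,dt .
\end{equation}
Only the region $\Omega<0$ can make this negative.

We will use the following consequence of Lemma~\ref{lm:loc}. Let $a\ge0$ be admissible, and let $Y=\int e^{it\Omega}F(t)\,dt$ with $\int\norm{e^{\beta|x|}F(t)}\,dt\le C\tau$. Up to a phase, $e^{it\Omega}$ is the translation by $ct$. Pairs of times at distance more than $T$ therefore contribute negligibly to $\sca Y{aY}$, and
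\begin{equation}\label{orth}
\sca Y{aY}\lesssim\int\norm{a^{1/2}F(t)}^2\,dt .
\end{equation}

\emph{Step 2: the region $\Omega<-\omega/4$.} Here $|k|>(1+\omega/4)/|c|$. So on this region $w|\Omega||k|^{-2}$ is dominated by an admissible cutoff $a\ge0$ supported in $|k|\ge(1+\omega/8)/|c|$. By \eqref{orth}, \eqref{tail} and \eqref{boot}, its contribution to \eqref{quad} has size
\[
\lesssim\tau\eta^2e^{-2d(1+\omega/8)/|c|}\le\tau\eta^2A_1^{2+\omega/8}.
\]

\emph{Step 3: the region $-\omega/4\le\Omega\le0$.} Fix a real Schwartz function $\Theta$ of time such that $\int\Theta(t)e^{i\kappa t}dt$ equals $1$ for $|\kappa|\le\omega/4$ and $0$ for $|\kappa|\ge\omega/2$. In the present region $\widehat Z$ is unchanged if $R_I$ is replaced by the time convolution $\Theta*R_I$. We claim that
\begin{equation}\label{slow}
\norm{\Theta*R_I}_{L^2(\R,\Yb)}\lesssim\eta^2\tau^{1/2}\qquad(0\le b<d).
\end{equation}
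Given this, \eqref{orth} with $a=w$ and \eqref{tail} bound the contribution of this region by $\tO(\tau\eta^4A_1^{2\theta})$, which finishes the proof.

To prove \eqref{slow}, let $\zeta_I=1_I\zeta$ and $\tilde\zeta=\Theta*\zeta_I$. By Lemma~\ref{lm:mod}, $i\partial_t\zeta_I-L_c\zeta_I$ consists of a term $\tO(\eta^2)$ on $I$ and two Dirac masses of size at most $\eta$. As $\tau\ge\eta^{-2}$, we get
\[
\norm{i\partial_t\tilde\zeta-L_c\tilde\zeta}_{L^2L^2}\lesssim\eta^2\tau^{1/2},\qquad\norm{\sca{i\tilde\zeta}{\partial_c\ph_c}}_{L^2(\R)}\lesssim\eta^5\tau^{1/2}.
\]
By Plancherel's theorem, $\norm{\partial_t\tilde\zeta}_{L^2L^2}\le\frac\omega2\norm{\tilde\zeta}_{L^2L^2}$. Integrating the inequality of Lemma~\ref{lm:coer} in time and absorbing this term, we find $\norm{\tilde\zeta}_{L^2L^2}\lesssim\eta^2\tau^{1/2}$.

Next we linearize \eqref{delay} at $W_*=(1-\chi)W_c+\M_cS_c$. By Lemma~\ref{lm:gs}(ii), Lemma~\ref{lm:steady} and \eqref{M2},
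\[
R_I=\rho'[W_*]\big((1-\chi)W_{\zeta_I}+\M_cR_I\big)+F\qquad\text{on }\R .
\]
In $\Yb$, the remainder $F$ is $\tO(\eta)$ on $[t_1,t_1+T]\cup[t_2,t_2+T]$, it is $\tO(\eta^2)$ on the rest of $I$, and it vanishes elsewhere. The linear operators in this equation commute with translations in time. We convolve with $\Theta$, take the norm in $L^2(\R,\Yb)$, and absorb the term with $\M_c$ by \eqref{M1}. Together with \eqref{M2} and the bound on $\tilde\zeta$, this proves \eqref{slow}.
\end{proof}

\subsection{Deceleration result}

We combine the two propositions by Gronwall's lemma and close the continuity argument.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume \eqref{boot} on $[0,t_*]$, and put
\[
\mathcal G:=\tfrac12\norm{\ph^\flat}^2+e[W_\ph]-H(\ph_c).
\]
By \eqref{local} and \eqref{mod}, $\mathcal G$ equals $(H-c\cdot P)(\ph_c+\zeta)-(H-c\cdot P)(\ph_c)$ up to $\tO(\eta^4)$. Taylor expansion and Lemma~\ref{lm:coer} give
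\[
\mathcal G=\tfrac12\sca\zeta{L_c\zeta}+O(\eta^3)\ge\tfrac\omega2\norm\zeta^2-C\eta^3,\qquad\mathcal G(0)=O(\eta^3).
\]
By \eqref{balance} and \eqref{ident},
\[
\dot{\mathcal G}=-J+(\dot X-c)\cdot\dot P+O(\eta^4|\dot P|+\norm f).
\]
We cover $[0,t]$ by consecutive intervals of length $\tau$ and sum the bounds of Proposition~\ref{prop:flux}. Using \eqref{sizes}, \eqref{rough} and $\int_0^\infty A^{2+\omega/8}\le Ce^{-d\omega\lambda/8}$, we obtain
\[
-\int_0^tJ\lesssim\eta^{11/4}+\eta^2e^{-d\omega\lambda/8}.
\]
With \eqref{modeq} it follows that
\[
\norm{\zeta(t)}^2\le o(\eta^2)+C\lambda\int_0^t\norm\zeta^2|\dot P|\,ds .
\]
By Proposition~\ref{prop:motion}, $\lambda\int|\dot P|\le C$. Gronwall's lemma thus yields $\norm\zeta=o(\eta)$ on $[0,t_*]$.

This improves the first condition in \eqref{boot}. The second and the third are improved by \eqref{modeq} and Proposition~\ref{prop:motion}. For the fourth, note that $\ph^\sharp$ is bounded in $L^2$ and has frequencies $|k|\ge\theta\lambda$. Hence $\norm{W_{\ph^\sharp}}\le Cc_0$, and $W_\ph(\cdot+X)-W_0$ is $O(c_0)$ in $L^2+L^\infty$. For $t_*=0$ the proof of \eqref{modeq} makes no use of the second condition, so all four conditions hold strictly at $t=0$. By continuity, \eqref{boot} holds on all of $[0,e^{M\lambda}]$.

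Now \eqref{law} follows from Proposition~\ref{prop:motion} and \eqref{modeq}. Lemma~\ref{lm:ad}, \eqref{local} and Lemma~\ref{lm:gs}(i) bound the left-hand side of \eqref{shape} by $C\eta$, which proves \eqref{shape}. Finally, $\norm{1_{|k|\ge\theta\lambda}\ph_c}\lesssim\eta^4$ by \eqref{tail}, so that $\sca{\ph^\flat}{\ph^\sharp}=O(\eta)$. By Lemma~\ref{lm:ad},
\[
\tfrac12\norm{\ph^\sharp}^2=H(\ph_{c_*})-H(\ph_c)-\mathcal G+O(\eta)=\tfrac m2(c_0^2-|c|^2)+o(c_0^2).
\]
Since $\ph(\cdot+X)-\ph_{\dot X}=\ph^\sharp(\cdot+X)+O(\eta)$, this proves \eqref{wake}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The deceleration carries over to the quantum dynamics. After a fixed rescaling of space and time, $\eps$ is a constant multiple of $\alpha^2$, where $\alpha$ is the coupling constant of the Fr\"ohlich model. Suppose that $H(\ph(0))$ is close enough to its minimum and that $u(0)=\psi[W_{\ph(0)}]$. By \cite[Corollary 1.3]{FRS21}, which builds on \cite{LMRSS21}, the Fr\"ohlich evolution of the product of $u(0)$ with the coherent state of $\ph(0)$ stays within $C\alpha^{-1}e^{Ct}$, in norm, of a product state with electron factor $u(t)$. Now fix $c_0$ and $\ph(0)$ as in Theorem~\ref{main} and let $\alpha\to\infty$. Then, for $t\le e^{M/c_0}$, the reduced density matrix of the electron is within $2e^{-\delta/(5c_0)}+o(1)$, in trace norm, of the projection onto $\psi_{\dot X(t)}(\cdot-X(t))$, where $X$ obeys \eqref{law}.

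We have not proved that the velocity tends to zero as $t\to\infty$. Our estimates show that the internal oscillations stay exponentially small in $1/c_0$, but not that they decay. Once $|c|$ is much smaller than $c_0$, they may change the resonant Fourier coefficient by more than its own size. For the same reason we need exponentially well prepared data. To go further one would need lower bounds, comparable to Proposition~\ref{prop:force}, for the damping of each internal mode. The condition on $\eps$ is used only in Lemma~\ref{lm:ad}. For fixed $\eps$ and $c_0\to0$, one would also have to control the radiation of the electron and its passage through the wake.

\begin{thebibliography}{99}

\bibitem{BNRS00} P.~Bechouche, J.~Nieto, E.~Ruiz Arriola, J.~Soler, On the time evolution of the mean-field polaron, J. Math. Phys. 41 (2000), 4293--4312.

\bibitem{BLL74} H.~J.~Brascamp, E.~H.~Lieb, J.~M.~Luttinger, A general rearrangement inequality for multiple integrals, J. Funct. Anal. 17 (1974), 227--237.

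\bibitem{dBE52} N.~G.~de Bruijn, P.~Erd\H os, Some linear and some quadratic recursion formulas II, Indag. Math. 14 (1952), 152--163.

\bibitem{BD02} L.~Bruneau, S.~De Bi\`evre, A Hamiltonian model for linear friction in a homogeneous medium, Comm. Math. Phys. 229 (2002), 511--542.

\bibitem{FRS21} D.~Feliciangeli, S.~Rademacher, R.~Seiringer, Persistence of the spectral gap for the Landau--Pekar equations, Lett. Math. Phys. 111 (2021), 19.

\bibitem{FRS22} D.~Feliciangeli, S.~Rademacher, R.~Seiringer, The effective mass problem for the Landau--Pekar equations, J. Phys. A 55 (2022), 015201.

\bibitem{FG17} R.~L.~Frank, Z.~Gang, Derivation of an effective evolution equation for a strongly coupled polaron, Anal. PDE 10 (2017), 379--422.

\bibitem{FrG14} J.~Fr\"ohlich, Z.~Gang, Emission of Cherenkov radiation as a mechanism for Hamiltonian friction, Adv. Math. 264 (2014), 183--235.

\bibitem{FGJS04} J.~Fr\"ohlich, S.~Gustafson, B.~L.~G.~Jonsson, I.~M.~Sigal, Solitary wave dynamics in an external potential, Comm. Math. Phys. 250 (2004), 613--642.

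\bibitem{GSS17} M.~Griesemer, J.~Schmid, G.~Schneider, On the dynamics of the mean-field polaron in the weak-coupling limit, arXiv:1609.00954.

\bibitem{Lak13} V.~D.~Lakhno, Davydov's solitons in a homogeneous nucleotide chain, arXiv:1305.3740.

\bibitem{LP48} L.~D.~Landau, S.~I.~Pekar, Effective mass of a polaron, Zh. Eksp. Teor. Fiz. 18 (1948), 419--423.

\bibitem{Len09} E.~Lenzmann, Uniqueness of ground states for pseudorelativistic Hartree equations, Anal. PDE 2 (2009), 1--27.

\bibitem{LS21} E.~Lenzmann, J.~Sok, A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order, Int. Math. Res. Not. (2021), 15040--15081.

\bibitem{LMRSS21} N.~Leopold, D.~Mitrouskas, S.~Rademacher, B.~Schlein, R.~Seiringer, Landau--Pekar equations and quantum fluctuations for the dynamics of a strongly coupled polaron, Pure Appl. Anal. 3 (2021), 653--676.

\bibitem{LRSS21} N.~Leopold, S.~Rademacher, B.~Schlein, R.~Seiringer, The Landau--Pekar equations: adiabatic theorem and accuracy, Anal. PDE 14 (2021), 2079--2100.

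\bibitem{Lieb77} E.~H.~Lieb, Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation, Stud. Appl. Math. 57 (1977), 93--105.

\bibitem{Rad22} S.~Rademacher, Traveling waves and effective mass for the regularized Landau--Pekar equations, arXiv:2211.08198.

\bibitem{SK87} H.~Segur, M.~D.~Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, Phys. Rev. Lett. 58 (1987), 747--750.

\bibitem{Wr22} J.~D.~Wright, A simple model of radiating solitary waves, arXiv:2202.06339.

\end{thebibliography}

\end{document}
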